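\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks \numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Global regularity for rotating fluids with no-slip walls]
{Global regularity for the Navier--Stokes equations with large Coriolis force and no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 3D Navier--Stokes--Coriolis equations with the no-slip boundary condition. The domain is either a smooth cylinder of arbitrary cross-section and orientation, which includes the half-space and the infinite layer, or a smooth bounded solid of revolution that does not meet the axis. We prove that every $H^1$ datum generates a global strong solution once the rotation speed exceeds a fixed power of its norm. We also show that, in every uniformly Lipschitz domain, weak solutions tend to zero at an algebraic rate as the speed goes to $\infty$. Both results come from whole-space Strichartz-type estimates, applied to the extension of the solution by zero.
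\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a viscous incompressible fluid in a rotating container $D\subset\R^3$ with rigid walls,
\begin{equation}\label{eq NSC}
\begin{cases}
 \partial_t u+u\cdot\nabla u-\Delta u+\Omega\, e\times u+\nabla p=0,\qquad \Div u=0,\\
 u|_{\partial D}=0,\qquad u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here the unit vector $e$ is the direction of the axis, $\Omega\in\R$ measures the speed of rotation, and the viscosity has been normalized to one. This is the basic model for contained rotating fluids (cf. \cite{Green,CDGG}).

In the absence of walls, fast rotation is known to give global regularity for large data. This was proved by Babin, Mahalov and Nicolaenko \cite{BMN} on tori, and by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG} in $\R^3$. The whole-space theorem has been refined in many ways (e.g. \cite{IT,FWW}), and it has been extended to a layer with periodic conditions in the vertical variable \cite{GRM,OT}. Cannone, Miao and Xue \cite{CMX} showed that the same mechanism works for the 2D supercritical quasi-geostrophic equation with a large dispersive term. They truncate the linear flow in frequency, prove a Strichartz-type estimate for the phase $\xi_1/|\xi|$, and use the resulting smallness in space-time norms in place of smallness of the data.

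Much less is known under the no-slip condition. For fixed $\Omega$, local well-posedness is available in general settings (cf. \cite{GIMMS,HM}). The limit $\Omega\to\infty$ has been studied for weak solutions between two plates, with small vertical viscosity \cite{GM,Mas,CDGG}, and in a vertical cylinder \cite{BDG}. Strong solutions have been obtained in a regime of small viscosity, under a stability condition on the Ekman layers (cf. \cite{MR08}). To our knowledge, the analogue of the theorems of \cite{BMN,CDGG} for \eqref{eq NSC} has remained open, even in a half-space or between two parallel plates.

Two difficulties stand in the way. First, the Coriolis term does not commute with the Stokes operator. It therefore contributes a term of size $\Omega$ to the $H^1$ estimate, and the classical local existence time shrinks to zero as $\Omega\to\infty$. Second, reflection on a sloping wall changes the wavelength of an inertial wave. Repeated reflections can focus the waves on attractors, as in the closely related problems of \cite{CSR,DWZ}. Thus rotation itself may carry energy to very small scales.

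We solve the problem here for smooth domains that are invariant under a translation, or under the rotations about an axis which they do not meet. Nothing is assumed about the shape of the cross-section or about the spectrum of the inertial waves.

We first recall the classical existence theory. Let $L^2_\sigma$ and $V$ be the closures in $L^2(D)$ and $H^1(D)$ of the smooth, compactly supported, divergence-free fields. We call an open set \emph{uniformly smooth} if the signed distance to its boundary is smooth, with bounded derivatives of all orders, in a tubular neighborhood of fixed width.

\begin{proposition}\label{prop class}
For every open set $D$ and every $u_0\in L^2_\sigma$, the system \eqref{eq NSC} has a global Leray--Hopf solution, that is, a weak solution with values in $V$ for a.e. $t$ such that
\begin{equation}\label{eq energy}
 \|u(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\dd t'\leq\|u_0\|_{L^2}^2,\qquad t>0.
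\end{equation}
If $D$ is uniformly smooth and $u_0\in V$, there is a maximal strong solution
\[
 u\in C([0,T^*[;V)\cap L^2_{\rm loc}([0,T^*[;H^2),\qquad \partial_tu\in L^2_{\rm loc}([0,T^*[;L^2).
\]
Every Leray--Hopf solution with the same datum equals $u$ on $[0,T^*[$. If $T^*<\infty$, then $\|\nabla u(t)\|_{L^2}$ is unbounded on $[0,T^*[$.
\end{proposition}

\begin{remark}
For fixed $\Omega$ the Coriolis term is a bounded skew-adjoint operator on $L^2$, so the proofs for $\Omega=0$ apply (cf. \cite{Hey,Sohr}). The time $T^*$ that they provide depends on $\Omega$.
\end{remark}

Our first result concerns weak solutions and requires no symmetry. We only assume that
\begin{equation}\label{eq Mink}
 \big|\{x\in B(x_0,\varrho):\dist(x,\partial D)<\delta\}\big|\leq C_0\,\delta\varrho^2
 \qquad\text{for all } x_0\in\R^3,\ 0<\delta\leq\varrho\leq1.
\end{equation}
This holds in every uniformly Lipschitz domain, bounded or not.

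\begin{theorem}\label{thm weak}
Let $D$ be an open set satisfying \eqref{eq Mink}, and let $|\Omega|\geq1$. Every Leray--Hopf solution of \eqref{eq NSC} can be written as $u=u^\flat+u^\sharp$ with
\[
 \|u^\flat\|_{L^4(\R^+;L^4)}+\|u^\sharp\|_{L^2(\R^+;L^4)}\leq C\,(1+\|u_0\|_{L^2})^2\,|\Omega|^{-1/160},
\]
where $C$ depends only on $C_0$.
\end{theorem}

For strong solutions we consider two classes of domains. In both, $\Sigma\subset\R^2$ is a uniformly smooth domain.
\begin{itemize}
\item[(C)] \emph{Cylinders.} $D=\Sigma\times\R$ in some orthonormal coordinates, and $e$ is arbitrary.
\item[(R)] \emph{Solids of revolution.} $e=e_3$ and $D=\{x:(x_3,r)\in\Sigma\}$, where $r=(x_1^2+x_2^2)^{1/2}$ and $\overline\Sigma$ is a compact subset of $\{r>0\}$.
\end{itemize}
The class (C) contains half-spaces and layers of any inclination, pipes, channels over a ridge, and the exterior of an infinite pillar. The class (R) consists of bounded containers, such as tori and annular tanks with sloping walls and rounded edges. The main result is the following.

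\begin{theorem}\label{thm main}
Let $D$ belong to {\rm(C)} or {\rm(R)}. There is a constant $C=C(D,e)$ with the following property. Let $u_0\in V$ and $M\triangleq1+\|u_0\|_{H^1}$. If
\[
 |\Omega|\geq C M^{4800},
\]
then the strong solution of \eqref{eq NSC} is global, and it is the only Leray--Hopf solution with datum $u_0$. Moreover,
\begin{equation}\label{eq conv}
 \|u\|_{L^4(\R^+\times D)}\leq CM^2|\Omega|^{-1/4800}.
\end{equation}
\end{theorem}

We have made no attempt to optimize the exponents.

Both proofs follow the idea of \cite{CMX,CDGG} that a frequency-truncated dispersive flow is small in space-time norms. We know no Strichartz estimate for inertial waves in $D$, so we cannot subtract the linear solution as is done there. We observe instead that, by the no-slip condition, the extension of $u$ by zero is an approximate \emph{free} wave at all frequencies well below $|\Omega|^{1/2}$. The estimates for such approximate waves are proved in Section \ref{sec Stri}, and Theorem \ref{thm weak} is deduced in Section \ref{sec weak}.

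Theorem \ref{thm main} is proved in Section \ref{sec main}. The symmetry of $D$ reduces regularity to the smallness of a norm that is critical for the 2D energy, so a gain is needed at every frequency of the cross-section. At low frequencies it comes from Theorem \ref{thm weak}. At intermediate frequencies it comes from 2D dispersion; unless $D$ is a cylinder parallel to $e$, the phase is exactly the phase $\xi_1/|\xi|$ of \cite{CMX}. At high frequencies it comes from the fact that tangential derivatives of $u$ are at most of size $|\Omega|^{1/3}$. The commutator and interpolation estimates are collected in the Appendix.

\begin{remark}
Several ingredients have antecedents. The principle that a fast skew-adjoint term helps when it has no eigenfunctions of finite dissipation is due to Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ}; see \cite{DGLM} for acoustic waves and no-slip walls. Cutting off test functions in a boundary strip goes back to Kato \cite{Kato}. Strichartz estimates are summed over short time intervals in \cite{BGT}. Regularity in a direction of invariance was used for rotating fluids by Majdoub and Paicu \cite{MP}, and tangential derivatives are the main tool of \cite{MR12}.
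\end{remark}

\begin{remark}
Theorem \ref{thm main} does not cover domains without symmetry, solids of revolution that meet the axis, or walls with edges. In the first two cases the gain that we obtain from dispersion is too small to compensate for the 3D scaling.
\end{remark}

\section{Preliminaries}\label{sec pre}

This section fixes the notation and records some elementary inequalities.
\\
$\diamond$ We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of $\Omega$, of $u_0$ and of time. Replacing $e$ by $-e$ if necessary, we take $\Omega\geq1$.
\\
$\diamond$ $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2$, and $L^p_TY=L^p(0,T;Y)$.
\\
$\diamond$ Elements of $V$ are extended by zero. The extension belongs to $H^1(\R^3)$ and is divergence-free.
\\
$\diamond$ $\mathbb P$ is the orthogonal projection onto $L^2_\sigma$, $\cA=-\mathbb P\Delta$, and $\cC u=\mathbb P(e\times u)$. In a uniformly smooth domain, $\|u\|_{H^2}\lesssim\|\cA u\|+\|u\|_{H^1}$ (cf. \cite{Hey}).
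\\
$\diamond$ For $k\in2^{\mathbb Z}$, $P_k$ is a smooth Littlewood--Paley projection on $\{k/2\leq|\xi|\leq2k\}$, and $P_{\leq k}$, $P_{>k}$ are the corresponding sums. A power of $\Omega$ used as a frequency is rounded to a dyadic number.
\\
$\diamond$ $\cB=\curl(-\Delta)^{-1}$ is the Biot--Savart operator of $\R^3$.

With $\omega=\curl u$ and $\Theta=\nabla u-u\otimes u$, a weak solution satisfies
\begin{equation}\label{eq vort}
 \partial_t\omega=\Omega\,e\cdot\nabla u+\curl\Div\Theta\qquad\text{in }\R^+\times D.
\end{equation}

Next we introduce coordinates $(y,z)$, with $y\in\Sigma$. In case (C) they are Cartesian, $z\in\R$, and we rotate the $y$-plane so that $e=(a,0,b)$ with $a\geq0$. In case (R), $y=(x_3,r)$, $z\in\mathbb T$ is the azimuth, and $a=1$. We denote by $U$ the components of $u$ in the associated orthonormal frame, regarded as a function of $y\in\R^2$ and $z$. The Jacobian $J(y)$ equals $1$ or $r$, so Lebesgue norms in $\dd x$ and in $\dd y\dd z$ are equivalent on $D$. Put
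\[
 \Gamma f\triangleq(\partial_zf,\kappa f),\qquad E_q\triangleq L^q_yL^2_z,\qquad E_*\triangleq L^4_yL^\infty_z,
\]
where $\kappa=0$ in case (C) and $\kappa=1$ in case (R). The Poincar\'e inequality in case (R) gives $\|\Gamma U\|\lesssim\|\nabla u\|$ in both cases. Ladyzhenskaya's inequality for the function $y\mapsto\|f(y,\cdot)\|_{L^2_z}$ and H\"older's inequality give
\begin{equation}\label{eq Lady}
 \|f\|_{E_4}^2\lesssim\|f\|\,\|\nabla_yf\|,\qquad \|fg\|\leq\|f\|_{E_*}\|g\|_{E_4}.
\end{equation}
For functions that do not vanish on $\partial D$, the first bound holds with $\|f\|_{H^1(D)}$ in place of $\|\nabla_y f\|$. The Gagliardo--Nirenberg inequalities in the variable $z$ give
\begin{equation}\label{eq GN}
 \|f\|_{E_*}\lesssim\|f\|_{E_4}^{1/2}\|\Gamma f\|_{E_4}^{1/2},\qquad
 \|f\|_{E_*}\lesssim\|f\|_{L^4}^{2/3}\|\Gamma f\|_{E_4}^{1/3}.
\end{equation}

Finally we cut off near the wall. For $0<\delta\leq1$, let $\chi$ be the convolution of the indicator function of $\{x\in D:\dist(x,\partial D)>2\delta\}$ with a radial mollifier supported in $B(0,\delta)$. Then $\chi$ is supported in $D$ away from $\partial D$, and $|\nabla^j\chi|\lesssim\delta^{-j}$. Also $\chi=1$ in $D\setminus N_\delta$, where $N_\delta=\{\dist(x,\partial D)\leq3\delta\}$. In cases (C) and (R), $\chi$ depends only on $y$.

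\begin{lemma}\label{lem layer}
Assume \eqref{eq Mink} and let $1\leq k\lesssim\delta^{-1}$. Let $\mathcal P$ be a Fourier multiplier whose symbol is bounded by $1$ and supported in $\{|\xi|\leq4k\}$. Then, for $f$ and $\Theta$ supported in $D$,
\begin{align}
 \|\mathcal P((1-\chi)f)\|&\lesssim(k\delta)^{1/2}\|f\|,\label{eq lay1}\\
 \delta^2\|\mathcal P(\chi\curl\Div\Theta)\|&\lesssim
 \min\big\{(k\delta)^{1/2}\|\Theta\|,\ (k\delta)^{1/3}k^{1/2}\|\Theta\|_{L^{3/2}}\big\}.\label{eq lay2}
\end{align}
In case {\rm(R)}, the bounds by $\|f\|$ and $\|\Theta\|$ also hold for multipliers in the variables $(y,z)$ acting on components in the moving frame.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem layer}]
If $\psi$ has spectrum in $\{|\xi|\leq4k\}$, then $\psi=\varphi_k*\psi$, where $\varphi_k=k^3\varphi(k\,\cdot)$ and $\varphi$ is a fixed Schwartz function. Using \eqref{eq Mink} on balls of radius $1/k$, we find $\sup_{x'}\int_{N_\delta}|\varphi_k(x-x')|\dd x\lesssim k\delta$. Schur's test and Bernstein's inequality then give, for $q\in\{2,3\}$,
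\[
 \|\psi\|_{L^q(N_\delta)}+\delta^2\|\chi\psi\|_{W^{2,q}}\lesssim(k\delta)^{1/q}\|\psi\|_{L^q}.
\]
Since $\|\psi\|_{L^3}\lesssim k^{1/2}\|\psi\|$, both estimates follow by duality. In case (R) we apply Schur's test in $y$ alone, and note that the frame and $J^{\pm1}$ have bounded derivatives on $D$.
\end{proof}

\section{Strichartz-type estimates for approximate free waves}\label{sec Stri}

Let $\nabla_0=(\partial_{y_1},\partial_{y_2},0)$. Denote by $\curl_0$ and $\Div_0$ the associated operators, and set $\cB_0=\curl_0(-\Delta_y)^{-1}$. For $k>0$ we consider three skew-adjoint operators $\cL$, each acting on a closed subspace $Y$ of a space $L^2(\R^d;H)$ with $H$ a Hilbert space.
\begin{itemize}
\item[(i)] $d=3$, $H=\mathbb C^3$ and $\cL=(e\cdot\nabla)\cB$. The space $Y$ consists of the divergence-free fields with spectrum in $\{k/2\leq|\xi|\leq2k\}$.
\item[(ii)] $d=2$, $H=L^2_z$ and $\cL=\partial_{y_1}\cB_0$. The space $Y$ consists of the fields with $\Div_0f=0$ and spectrum in $\{k/2\leq|\xi_y|\leq2k\}$.
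\item[(iii)] $d=2$, $H=L^2(\R_z)$ and $\cL=(k/\zeta)\partial_z\cB$, where $0<\zeta\leq k/100$. The space $Y$ consists of the divergence-free fields with spectrum in $\{k/2\leq|\xi_y|\leq2k,\ \zeta\leq|\xi_z|<2\zeta\}$.
\end{itemize}
In this section $L^\infty$ stands for $L^\infty(\R^d;H)$. Our aim is the following estimate.

\begin{proposition}\label{prop Stri}
Let $(\cL,Y)$ be as in {\rm(i)}, {\rm(ii)} or {\rm(iii)}. Let $\varpi>0$, $0<\eta\leq1$ and $\eta^{-4/5}\varpi^{-1}\leq T\leq\infty$. If $m,g\in L^2_TY$ satisfy $\partial_tm=\varpi(\cL m+g)$, then
\[
 \|m\|_{L^2_TL^\infty}\lesssim k^{d/2}\eta^{1/5}\big(\|m\|_{L^2_TL^2}+\eta^{-1}\|g\|_{L^2_TL^2}\big).
\]
\end{proposition}

We begin with the free evolution. Case (ii) is a version of the estimate of \cite{CMX}. The sharp decay rates in cases (i) and (ii) are found in \cite{KLT} and \cite{EW}; we include the short proof of what we need.

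\begin{lemma}\label{lem disp}
In each of the three cases, $\|e^{s\cL}f\|_{L^4(\R;L^\infty)}\lesssim k^{d/2}\|f\|$ for all $f\in Y$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem disp}]
On the plane orthogonal to $\xi$, the Hermitian matrix $i|\xi|^{-1}\xi\times$ has eigenvalues $\pm1$. Decomposing $f$ accordingly and rescaling, we may take $k=1$ and replace $e^{s\cL}$ by a scalar multiplier $e^{\pm is\theta(\xi)}$. Let $\varphi$ be a smooth function supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. We claim that
\begin{equation}\label{eq kernel}
 \Big|\int_{\R^d}\varphi(|\xi|)^2e^{is\theta(\xi)+ix\cdot\xi}\dd\xi\Big|\lesssim|s|^{-1/2}.
\end{equation}

In cases (i) and (ii), $\theta=n\cdot\xi/|\xi|$ for a unit vector $n$. Integration over spheres bounds the left side by $C\int_{1/4}^4|sn+\varrho x|^{-1/2}\dd\varrho$. If $|x|\leq|s|/8$, then $|sn+\varrho x|\geq|s|/2$. Otherwise we use $|sn+\varrho x|\geq|x||\varrho-\varrho_0|$, which holds for some $\varrho_0\in\R$. Either way \eqref{eq kernel} follows.

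In case (iii), for fixed $\xi_z$, the phase is $\theta=\lambda(\varrho^2+\mu^2)^{-1/2}$ with $\varrho=|\xi|$, $1\leq|\lambda|\leq2$ and $|\mu|\leq1/50$. Then $|\partial_\varrho^2\theta|\gtrsim1$ on $[1/4,4]$. Van der Corput's lemma on each ray gives \eqref{eq kernel}, uniformly in $\xi_z$ and hence in the operator norm of $H$.

The lemma follows from \eqref{eq kernel} by the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop Stri}]
Use the time $s=\varpi t$ and put $S=\eta^{-4/5}$. Divide $]0,\varpi T[$ into intervals $I$ with $S\leq|I|\leq2S$. In each of them choose $s_0$ with $\|m(s_0)\|\leq S^{-1/2}\|m\|_{L^2(I;L^2)}$. Duhamel's formula from $s_0$, Lemma \ref{lem disp} and H\"older's inequality give
\begin{align*}
 \|m\|_{L^2(I;L^\infty)}&\lesssim S^{1/4}k^{d/2}\big(\|m(s_0)\|+\|g\|_{L^1(I;L^2)}\big)\\
 &\lesssim k^{d/2}\big(S^{-1/4}\|m\|_{L^2(I;L^2)}+S\|g\|_{L^2(I;L^2)}\big).
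\end{align*}
Now $S^{-1/4}=\eta^{1/5}$ and $S=\eta^{1/5}\eta^{-1}$. It remains to sum the squares over $I$.
\end{proof}

\section{Proof of Theorem \ref{thm weak}}\label{sec weak}

In this section $P_k$ acts on $\R^3$, $M_0=1+\|u_0\|$ and $\delta=\Omega^{-1/2}$. Put $k_-=\Omega^{-1/40}$ and $k_+=\Omega^{1/24}$. For $k_-<k\leq k_+$, define
\[
 m\triangleq P_k\cB(\chi\omega),\qquad h\triangleq P_ku-m=P_k\cB((1-\chi)\omega).
\]
After multiplication by $\chi$, the equation \eqref{eq vort} holds in all of $\R^3$. Hence
\[
 \partial_tm=\Omega\big((e\cdot\nabla)\cB m+g\big),
\]
where
\[
 g=(e\cdot\nabla)\cB h-P_k\cB\big((1-\chi)\,e\cdot\nabla u\big)+\delta^2P_k\cB(\chi\curl\Div\Theta).
\]
We apply Lemma \ref{lem layer} at the frequency $\max\{1,k\}$. In doing so we split $\Theta$ into $\nabla u$ and $u\otimes u$, and use
\[
 \|u\otimes u\|_{L^{3/2}}\lesssim M_0\|\nabla u\|,\qquad (k_+\delta)^{1/3}k_+^{1/2}\lesssim\eta\triangleq\Omega^{-1/8}.
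\]
Together with \eqref{eq energy}, this gives
\[
 \|m\|_{L^2(\R^+;L^2)}+\eta^{-1}\big(\|g\|_{L^2(\R^+;L^2)}+\|h\|_{L^2(\R^+;L^2)}\big)\lesssim k^{-1}M_0^2.
\]
Proposition \ref{prop Stri}, case (i), for $m$ and Bernstein's inequality for $h$ yield
\[
 \|P_ku\|_{L^2(\R^+;L^\infty)}\lesssim k^{1/2}\Omega^{-1/40}M_0^2.
\]
Interpolating with $\|P_ku\|_{L^2(\R^+;L^2)}\lesssim k^{-1}M_0$ and summing, we obtain
\[
 \sum_{k_-<k\leq k_+}\|P_ku\|_{L^2(\R^+;L^4)}\lesssim k_-^{-1/4}\Omega^{-1/80}M_0^2\lesssim\Omega^{-1/160}M_0^2.
\]

The remaining frequencies are handled by the embedding $\dot H^{3/4}\hookrightarrow L^4$:
\[
 \|P_{>k_+}u\|_{L^4}\lesssim k_+^{-1/4}\|\nabla u\|,\qquad
 \|P_{\leq k_-}u\|_{L^4}\lesssim k_-^{1/4}\|u\|^{1/2}\|\nabla u\|^{1/2}.
\]
In view of \eqref{eq energy}, the theorem holds with $u^\flat=P_{\leq k_-}u$ and $u^\sharp=P_{>k_-}u$.

\section{Proof of Theorem \ref{thm main}}\label{sec main}

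From now on $P_k$ acts in the variable $y\in\R^2$, and $\Omega$ is larger than a constant depending on $D$ and $e$. Let $u$ be the maximal strong solution, and put
\[
 G(t)\triangleq\|U(t)\|_{E_*}^4.
\]
By \eqref{eq Lady} and \eqref{eq GN}, $G$ is locally integrable on $[0,T^*[$. We fix $T<T^*$ such that
\begin{equation}\label{eq boot}
 \int_0^TG(t)\dd t\leq1,
\end{equation}
and we shall prove that
\begin{equation}\label{eq claim}
 \|U\|_{L^4_TE_*}\lesssim M^2\Omega^{-1/2400}.
\end{equation}
To this end we split $U=P_{\leq k_1}U+U_{\rm mid}+P_{>k_2}U$, where
\[
 k_1=\Omega^{1/100},\qquad k_2=\Omega^{2/5}\ \text{ if }a>0,\qquad k_2=\Omega^{3/10}\ \text{ if }a=0.
\]

\subsection{A priori estimates.}

We call a vector field $Z$ on $\overline D$ \emph{admissible} if it is smooth, bounded with all its derivatives, divergence-free and tangent to $\partial D$, and if its components in the frame do not depend on $z$. We write $L_Zu=Z\cdot\nabla u-u\cdot\nabla Z$. The generator $X$ of the symmetry is admissible, and the components of $L_Xu$ are $\partial_zU$.

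\begin{lemma}\label{lem apri}
Under the assumption \eqref{eq boot},
\begin{gather}
 \|\Gamma U\|_{L^\infty_TL^2}+\|\nabla_y\Gamma U\|_{L^2_TL^2}+\|U\|_{L^4_TE_4}+\|\Gamma U\|_{L^4_TE_4}+\|\Theta\|_{L^2_TL^2}\lesssim M,\label{eq ap1}\\
 \|\nabla u\|_{L^\infty_TL^2}^2\lesssim M^2(1+\Omega^2T).\label{eq ap2}
\end{gather}
Moreover, for each admissible $Z$,
\begin{equation}\label{eq ap3}
 \|L_Zu\|_{L^\infty_TL^2}\lesssim_Z K,\qquad
 K\triangleq\begin{cases}M\Omega^{1/3}&\text{if }a>0,\\ M\Omega^{1/4}&\text{if }a=0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem apri}]
Lemma \ref{lem comm} with $Z=X$, Gronwall's inequality and \eqref{eq energy} bound the first two terms of \eqref{eq ap1}. The other three follow from \eqref{eq Lady} and \eqref{eq boot}.

Put $R\triangleq\partial_tu+\Omega\cC u=-\cA u-\mathbb P(u\cdot\nabla u)$. By \eqref{eq Lady},
\[
 \|u\cdot\nabla u\|^2\lesssim G^{1/2}\|\nabla u\|\,\|u\|_{H^2}.
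\]
Testing the equation with $\cA u$ and using Young's inequality, we get for some $c>0$
\begin{equation}\label{eq H1}
 \frac{d}{dt}\|\nabla u\|^2+c\big(\|u\|_{H^2}^2+\|R\|^2\big)\lesssim G\|\nabla u\|^2+\|u\|_{H^1}^2+\Omega|(\cC u,\cA u)|.
\end{equation}
The last term is at most $C\Omega M\|u\|_{H^2}$. So it can be replaced by $\Omega^2M^2$, and \eqref{eq ap2} follows.

To prove \eqref{eq ap3}, fix $t\in[0,T]$ and $0<\tau\leq1$. If $t\leq\tau$, take $t_0=0$. Otherwise use \eqref{eq energy} to choose $t_0\in[t-\tau,t]$ with $\|\nabla u(t_0)\|^2\leq M^2/\tau$. In both cases, with $I=[t_0,t]$ and $w=L_Zu$,
\[
 \|u(t_0)\|_{H^1}^2+\|w(t_0)\|^2\lesssim M^2/\tau,\qquad \int_I\big(\|u\|_{H^1}^2+\|w\|^2\big)\dd t'\lesssim M^2.
\]

If $a>0$, we take $\tau=\Omega^{-2/3}$. Then \eqref{eq H1} gives
\[
 \int_I\|R\|^2\dd t'\lesssim M^2(\tau^{-1}+\Omega^2\tau)\lesssim M^2\Omega^{4/3}.
\]
By \eqref{eq Lie} and \eqref{eq rem1},
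\[
 \|w(t)\|^2\lesssim M^2\tau^{-1}+\big(\|R\|_{L^2(I;L^2)}+\Omega M\tau^{1/2}\big)M\lesssim M^2\Omega^{2/3}.
\]

If $a=0$, we take $\tau=\Omega^{-1/2}$. Lemma \ref{lem vert} and \eqref{eq ap1} give $\|\cC u\|_{H^1}\lesssim M$. Integration by parts and the trace inequality then yield
\[
 |(\cC u,\cA u)|=|(\cC u,\Delta u)|\lesssim M\|u\|_{H^1}^{1/2}\|u\|_{H^2}^{1/2}.
\]
So the last term of \eqref{eq H1} can be replaced by $(\Omega M)^{4/3}\|u\|_{H^1}^{2/3}$, and
\[
 \int_I\|R\|^2\dd t'\lesssim M^2\big(\tau^{-1}+\Omega^{4/3}\tau^{2/3}\big)\lesssim M^2\Omega.
\]
By \eqref{eq Lie} and \eqref{eq rem2},
\[
 \|w(t)\|^2\lesssim M^2\tau^{-1}+M\|R\|_{L^2(I;L^2)}+\Omega M^2\tau\lesssim M^2\Omega^{1/2}.\qedhere
\]
\end{proof}

\subsection{High frequencies.}

We first claim that, on $[0,T]$,
\begin{equation}\label{eq E8}
 \|U\|_{E_8}^{8/3}\lesssim M^{2/3}K\|\nabla u\|.
\end{equation}
If $\|\nabla u\|\geq M$, this follows from Lemma \ref{lem aniso} and \eqref{eq ap3}. If $\|\nabla u\|\leq M\leq K$, it follows from the 2D inequality $\|U\|_{E_8}\lesssim\|U\|^{1/4}\|\nabla_yU\|^{3/4}$.

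Since $\|P_{>k_2}U\|\lesssim\min\{M,k_2^{-1}\|\nabla u\|\}$, interpolation and \eqref{eq E8} give
\[
 \|P_{>k_2}U\|_{E_4}^4\lesssim\|P_{>k_2}U\|^{4/3}\|U\|_{E_8}^{8/3}\lesssim MKk_2^{-1}\|\nabla u\|^2.
\]
In both cases $Kk_2^{-1}\lesssim M\Omega^{-1/20}$, so that $\|P_{>k_2}U\|_{L^4_TE_4}\lesssim M\Omega^{-1/80}$. By \eqref{eq GN} and \eqref{eq ap1},
\begin{equation}\label{eq high}
 \|P_{>k_2}U\|_{L^4_TE_*}\lesssim M\Omega^{-1/160}.
\end{equation}

\subsection{Intermediate frequencies.}

Here $k_1<k\leq k_2$ and $\eta\triangleq\Omega^{-1/100}$. We shall show that
\begin{equation}\label{eq mid}
 \|U_{\rm mid}\|_{L^4_TE_*}\lesssim M\Omega^{-1/2000}\log\Omega.
\end{equation}

\emph{The case $a>0$.} Take $\delta=\Omega^{-1/2}$, so that $(k\delta)^{1/2}+k^{-1}\lesssim\eta$. Let $W$ and $F$ be the components of $\omega$ and of $e\cdot\nabla u$. In the coordinates $(y,z)$ we have
\[
 W=\curl_0U+\ell_1,\qquad 0=\Div_0U+\ell_2,\qquad F=a\,\partial_{y_1}U+\ell_3.
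\]
Each $\ell_j$ is linear in $\Gamma U$, with coefficients that are constant in case (C) and smooth functions of $r$ in case (R). Since $\Gamma U$ vanishes on the wall, \eqref{eq energy} and \eqref{eq ap1} give
\begin{equation}\label{eq ell}
 \|P_k\ell_j\|_{L^2_TL^2}\lesssim k^{-1}\|\nabla_y\ell_j\|_{L^2_TL^2}\lesssim\eta M.
\end{equation}
The identity $-\Delta_y=\curl_0\curl_0-\nabla_0\Div_0$ shows that
\[
 U=\cB_0(W-\ell_1)+(-\Delta_y)^{-1}\nabla_0\ell_2.
\]
Let $Q$ be the projection on $\{|\xi_z|\leq k\}$, and define
\[
 m\triangleq P_kQ\cB_0(\chi W),\qquad
 h\triangleq P_kQU-m=P_kQ\Big(\cB_0\big((1-\chi)W-\ell_1\big)+(-\Delta_y)^{-1}\nabla_0\ell_2\Big).
\]
From \eqref{eq vort} we obtain $\partial_tm=a\Omega(\partial_{y_1}\cB_0m+g)$, where
\[
 g=\partial_{y_1}\cB_0h+a^{-1}P_kQ\cB_0\big(\ell_3-(1-\chi)F+\delta^2\chi\curl\Div\Theta\big)
\]
and the last term is written in components. Lemma \ref{lem layer}, \eqref{eq ap1} and \eqref{eq ell} imply
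\begin{equation}\label{eq mgh}
 \|m\|_{L^2_TL^2}+\eta^{-1}\big(\|g\|_{L^2_TL^2}+\|h\|_{L^2_TL^2}\big)\lesssim k^{-1}M.
\end{equation}
We also have
\[
 \|P_k(1-Q)U\|_{L^2_TL^2}\lesssim k^{-2}\|\nabla_y\partial_zU\|_{L^2_TL^2}\lesssim\eta k^{-1}M.
\]

Suppose that $T\geq\eta^{-4/5}(a\Omega)^{-1}$. We apply Proposition \ref{prop Stri}, case (ii), to $m$, and Bernstein's inequality to $h$ and $P_k(1-Q)U$. This gives $\|P_kU\|_{L^2_TE_\infty}\lesssim\eta^{1/5}M$. Interpolating with \eqref{eq energy}, we find
\begin{equation}\label{eq block}
 \|P_kU\|_{L^4_TE_4}\lesssim\eta^{1/10}M.
\end{equation}
For smaller $T$, Bernstein's inequality gives
\[
 \|P_kU\|_{L^4_TE_4}^4\lesssim Tk^2M^4\lesssim\eta^{-4/5}(k\delta)^2M^4\lesssim\eta^{16/5}M^4,
\]
and \eqref{eq block} holds again. There are $O(\log\Omega)$ values of $k$, so \eqref{eq mid} follows from \eqref{eq GN} and \eqref{eq ap1}.

\emph{The case $a=0$.} Now $D$ is a cylinder parallel to $e$, and we may take $e\cdot\nabla=\partial_z$ and $U=u$. Waves with horizontal frequency $k$ and vertical frequency $\zeta\ll k$ oscillate at the slower rate $\Omega\zeta/k$, and we adapt the boundary strip to that rate.

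By the Cauchy--Schwarz inequality in $\xi_z$ and \eqref{eq ap1}, the parts of $U_{\rm mid}$ with $|\xi_z|<\Omega^{-1/200}$ or $|\xi_z|\geq\Omega^{1/200}$ are $O(M\Omega^{-1/400})$ in $L^4_TE_*$. For a dyadic $\zeta$ between these two bounds, let $Q$ be the projection on $\{\zeta\leq|\xi_z|<2\zeta\}$, and put
\[
 \varpi=\Omega\zeta/k,\qquad\delta=\varpi^{-1/2}.
\]
Then $\zeta\leq k/100$ and
\[
 (k\delta)^{1/2}=\big(k^3/(\Omega\zeta)\big)^{1/4}\lesssim\Omega^{-19/800}\leq\eta.
\]
Define $m\triangleq P_kQ\cB(\chi\omega)$ and $h\triangleq P_kQu-m=P_kQ\cB((1-\chi)\omega)$. By \eqref{eq vort}, $\partial_tm=\varpi(\cL m+g)$, with $\cL=(k/\zeta)\partial_z\cB$ and
\[
 g=\cL h-P_kQ\cL\big((1-\chi)u\big)+\delta^2P_kQ\cB(\chi\curl\Div\Theta).
\]
The operator $\cL$ is bounded, uniformly in $k$ and $\zeta$, on the frequencies involved. The Poincar\'e inequality in the strip gives
\[
 \|(1-\chi)u\|\lesssim\delta\|\nabla u\|\lesssim\eta k^{-1}\|\nabla u\|.
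\]
With Lemma \ref{lem layer}, this shows that \eqref{eq mgh} holds. We now argue as before, using case (iii) of Proposition \ref{prop Stri} if $T\geq\eta^{-4/5}\varpi^{-1}$ and Bernstein's inequality otherwise. We obtain \eqref{eq block} for $P_kQu$. There are $O(\log^2\Omega)$ pairs $(k,\zeta)$, so \eqref{eq GN} and \eqref{eq ap1} again give \eqref{eq mid}.

\subsection{Low frequencies.}

By Proposition \ref{prop class}, $u$ agrees on $[0,T]$ with a global Leray--Hopf solution, to which Theorem \ref{thm weak} applies. Let $\phi(t)=\|P_{\leq k_1}U(t)\|_{L^4}$. On the one hand,
\[
 \phi\lesssim\|u^\flat\|_{L^4}+\|u^\sharp\|_{L^4}.
\]
On the other hand, Sobolev's inequality in $z$, Bernstein's inequality in $y$ and \eqref{eq ap1} give $\phi\lesssim k_1^{1/2}M$. Therefore $\phi^4\lesssim\|u^\flat\|_{L^4}^4+k_1M^2\|u^\sharp\|_{L^4}^2$, and
\[
 \int_0^T\phi^4\dd t\lesssim M^8\big(\Omega^{-1/40}+\Omega^{1/100-1/80}\big)\lesssim M^8\Omega^{-1/400}.
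\]
The second inequality of \eqref{eq GN} and \eqref{eq ap1} now yield
\begin{equation}\label{eq low}
 \|P_{\leq k_1}U\|_{L^4_TE_*}\lesssim M^{5/3}\Omega^{-1/2400}.
\end{equation}

\subsection{Global existence.}

Adding \eqref{eq high}, \eqref{eq mid} and \eqref{eq low} proves \eqref{eq claim}. Hence, if $\Omega\geq CM^{4800}$ with $C$ large, the assumption \eqref{eq boot} implies $\int_0^TG\dd t\leq1/2$. By continuity, \eqref{eq boot} holds for every $T<T^*$. Then \eqref{eq ap2} and Proposition \ref{prop class} show that $T^*=\infty$ and that $u$ is the only Leray--Hopf solution. Finally, \eqref{eq conv} follows from $\|U\|_{L^4}^2\leq\|U\|_{E_4}\|U\|_{E_*}$, \eqref{eq ap1} and \eqref{eq claim}. This completes the proof of Theorem \ref{thm main}.

\section{Appendix}

We begin with the commutator estimates. Throughout this section $D$ belongs to (C) or (R). For an admissible field $Z$, put $B=\nabla Z+(\nabla Z)^{\mathsf T}$. As $Z$ is divergence-free and tangent to the wall,
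\begin{equation}\label{eq adj}
 -(f,L_Z\varphi)=(L_Zf+Bf,\varphi)\qquad\text{for }f,\varphi\in H^1(D).
\end{equation}
The flow of $Z$ consists of volume-preserving diffeomorphisms of $D$, and push-forward by these preserves $L^2_\sigma$ and $V$. Taking difference quotients, we see that $L_Z$ maps $V\cap H^2$ into $V$, and $L^2_\sigma\cap H^1$ into $L^2_\sigma$.

\begin{lemma}\label{lem vert}
Assume that $a=0$, and let $Z$ be admissible. For $u\in V\cap H^2$,
\[
 \|\cC u\|_{H^1}+\|[L_Z,\cC]u\|_{H^1}\lesssim\|u\|+\|\partial_zu\|.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem vert}]
We use the classical div-curl estimate: if $f\in L^2_\sigma$ and $\curl f\in L^2$, then $\|f\|_{H^1}\lesssim\|\curl f\|+\|f\|$. For $f\in L^2_\sigma$ we have $\curl\cC f=-\partial_zf$. Hence
\begin{equation}\label{eq CH1}
 \|\cC f\|_{H^1}\lesssim\|\Lambda f\|,\qquad\Lambda\triangleq(1-\partial_z^2)^{1/2},
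\end{equation}
which is the first bound.

Let $f=[L_Z,\cC]u\in L^2_\sigma$. Since $L_Z$ commutes with $\partial_z$, we have $\curl f=[\curl,L_Z]\cC u$. This commutator is of first order, so $\|\curl f\|\lesssim\|\Lambda u\|$. It remains to bound $\|f\|$. By \eqref{eq CH1}, $\|L_Z\cC u\|\lesssim\|\Lambda u\|$. The operator $\Lambda$ commutes with $L_Z$ and $\cC$. So for $\varphi\in L^2_\sigma$, \eqref{eq adj} and \eqref{eq CH1} give
\[
 |(\cC L_Zu,\varphi)|=|(L_Z\Lambda u,\cC\Lambda^{-1}\varphi)|\lesssim\|\Lambda u\|\,\|\cC\Lambda^{-1}\varphi\|_{H^1}\lesssim\|\Lambda u\|\,\|\varphi\|.
\]
The div-curl estimate for $f$ completes the proof.
\end{proof}

\begin{lemma}\label{lem comm}
Let $u$ be a strong solution, $Z$ an admissible field, $w=L_Zu$ and $R=\partial_tu+\Omega\cC u$. Then, for a.e. $t$,
\begin{equation}\label{eq Lie}
 \frac{d}{dt}\|w\|^2+\|\nabla w\|^2\leq C\big(G\|w\|^2+\|u\|_{H^1}^2+|\mathcal E|\big),
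\end{equation}
where
\begin{align}
 |\mathcal E|&\lesssim(\|R\|+\Omega\|u\|)\|w\|&&\text{in all cases},\label{eq rem1}\\
 |\mathcal E|&\lesssim\|R\|\|w\|+\Omega(\|u\|+\|\partial_zu\|)^2&&\text{if }a=0.\label{eq rem2}
\end{align}
If $Z=X$, the terms $\|u\|_{H^1}^2$ and $|\mathcal E|$ can be omitted from \eqref{eq Lie}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem comm}]
For a.e. $t$ we have $w\in V$ and $L_Zw\in L^2_\sigma$. We test the equation with $-L_Zw$; the pressure does not contribute.

\emph{The time derivative and the Coriolis term.} Define $\mathcal E$ by
\[
 -(R,L_Zw)=\frac12\frac{d}{dt}\|w\|^2+\mathcal E.
\]
By \eqref{eq adj} and mollification in time,
\begin{equation}\label{eq E}
 \mathcal E=(B\partial_tu,w)-\Omega(e\times u,L_Zw).
\end{equation}
Apply \eqref{eq adj} to $f=e\times u$. The field $L_Z(e\times u)-e\times w$ is pointwise $O(|u|)$, and $(e\times w,w)=0$. This gives \eqref{eq rem1}. If $a=0$, we replace $e\times u$ by $\cC u$ in \eqref{eq E} and use $(\cC w,w)=0$, to get
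\[
 \mathcal E=(BR,w)+\Omega([L_Z,\cC]u,L_Zu).
\]
Then \eqref{eq rem2} follows from \eqref{eq adj} and Lemma \ref{lem vert}.

\emph{The viscous term.} The operator $[L_Z,\Delta]+B\Delta$ is of second order. For $\varphi$ smooth and compactly supported in $D$, one integration by parts therefore gives
\[
 (\Delta u,L_Z\varphi)=(\nabla w,\nabla\varphi)+O(\|u\|_{H^1}\|\varphi\|_{H^1}).
\]
By density we may take $\varphi=w$. Since $\|w\|\lesssim\|u\|_{H^1}$, the error is at most $\frac18\|\nabla w\|^2+C\|u\|_{H^1}^2$.

\emph{The nonlinear term.} We have
\[
 L_Z(u\cdot\nabla u)=w\cdot\nabla u+u\cdot\nabla w+(u\otimes u):\nabla^2Z.
\]
Also $(u\cdot\nabla w,w)=0$ and $(w\cdot\nabla u,w)=-(w\cdot\nabla w,u)$. By \eqref{eq adj} and \eqref{eq Lady},
\[
 |(u\cdot\nabla u,L_Zw)|\lesssim G^{1/4}\|w\|^{1/2}\|\nabla w\|^{1/2}\big(\|\nabla w\|+\|u\|_{H^1}\big).
\]
Young's inequality now gives \eqref{eq Lie}.

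If $Z=X$, then $B=0$, $\nabla^2Z=0$, and $L_Z$ commutes with $\Delta$ and with $e\times$. So $\mathcal E$ and all the error terms containing $\|u\|_{H^1}$ vanish.
\end{proof}

The last lemma shows that control of tangential derivatives is enough to improve the 2D Gagliardo--Nirenberg inequality.

\begin{lemma}\label{lem aniso}
There are admissible fields $Z_0,Z_1,Z_2$ such that, for every $u\in V$,
\[
 \|U\|_{E_8}\lesssim\|u\|^{1/4}\Big(\|u\|+\sum_{j=0}^2\|L_{Z_j}u\|\Big)^{3/8}\|u\|_{H^1}^{3/8}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem aniso}]
Let $\mathsf d$ be the signed distance to $\partial\Sigma$, positive in $\Sigma$ and smooth where $|\mathsf d|<4d_0$. Choose a smooth function $\vartheta$ with $\vartheta(s)=s$ for $|s|\leq2d_0$ and $\vartheta'(s)=0$ for $|s|\geq3d_0$. Choose a smooth function $\beta$ with $\beta(s)=0$ for $s\leq d_0$ and $\beta(s)=1$ for $s\geq2d_0$. Put
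\[
 \psi_0=\vartheta(\mathsf d),\qquad\psi_1=\beta(\mathsf d)\sin y_1,\qquad\psi_2=\beta(\mathsf d)\cos y_1,\qquad Z_j=J^{-1}(\nabla_y^\perp\psi_j,0).
\]
These fields are admissible, and $\max_j|Z_j|\gtrsim1$ on a uniform neighborhood of $\overline\Sigma$.

For $g\in H^1(\R^2)$, the inequality $\|g\|_{L^8}\lesssim\|g\|^{1/4}\|\nabla g\|^{3/4}$ and the scaling $(y_1,y_2)\mapsto(\lambda y_1,y_2/\lambda)$ give
\begin{equation}\label{eq an}
 \|g\|_{L^8}^8\lesssim\|g\|^2\|\partial_1g\|^3\|\partial_2g\|^3.
\end{equation}
Let $f(y)=\|U(y,\cdot)\|_{L^2_z}$. Then $f\in H^1(\R^2)$ is supported in $\overline\Sigma$, and
\[
 \|\nabla f\|\lesssim\|\nabla u\|,\qquad\|Z_j\cdot\nabla f\|\lesssim\|u\|+\|L_{Z_j}u\|.
\]
Take a partition of unity subordinate to discs of a small fixed radius, with bounded overlap. On each disc meeting $\overline\Sigma$, one of the fields $Z_j$ becomes $\partial_1$ in flow-box coordinates with uniform bounds. We apply \eqref{eq an} to each piece of $f$ in these coordinates. Summing over the pieces gives the result.
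\end{proof}

\end{document}
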